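\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{con}[theorem]{Conjecture}
\numberwithin{equation}{section}
\newcommand{\e}{\varepsilon}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\T}{\mathbb T}
\newcommand{\II}{\mathbf I}
\newcommand{\one}{\mathbf 1}
\newcommand{\En}{\mathcal E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cT}{\mathcal T}
\newcommand{\Av}{\operatorname{Av}}

\begin{document}
\title[Fourier series and the integral modulus of continuity]
{Almost everywhere convergence of Fourier series under a logarithmic integral modulus of continuity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Fourier series of an integrable function converges almost everywhere if its $L^1$ modulus of continuity is $O(1/\log(1/t))$. This answers a classical question, and a somewhat weaker condition is in fact enough. The same estimate shows that the partial sums of every integrable function are $o\big(e^{-c(\log\log n)^{1/3}}\log n\big)$ almost everywhere.
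\end{abstract}

\maketitle

\section{Introduction}
For $f\in L^1(\T)$, $\T=\mathbb R/\mathbb Z$, let $S_nf$ be the $n$th partial sum of its Fourier series, and let
$$\omega(f,t)=\sup_{|h|\le t}\|f(\cdot+h)-f\|_{L^1}$$
be its integral modulus of continuity.

By Dini's test and Fubini's theorem, $S_nf\to f$ almost everywhere if $\int_0^1\omega(f,t)\,dt/t<\infty$. In the opposite direction, Prokhorenko constructed an almost everywhere divergent Fourier series with $\omega(f,t)=O(1/\log\log\frac1t)$. Using Konyagin's construction \cite{K}, Antonov obtained one with $\omega(f,t)=O\big((\log\log\frac1t/\log\frac1t)^{1/2}\big)$; see \cite{M} for these results and their history. The question whether the borderline condition
\begin{equation}\label{zyg}
\omega(f,t)=O\Big(\frac1{\log(1/t)}\Big)
\end{equation}
implies convergence almost everywhere is usually attributed to Zygmund \cite{Z}. The convergence theorems for Orlicz classes do not cover it. Indeed, $1/(x\log^2x)$ on $(0,1/2)$ satisfies (\ref{zyg}) but is not in $L\log L$, so neither Antonov's theorem \cite{A} nor the $L\log L$ theorem of the recent preprint \cite{O} applies to the whole class.

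A companion problem concerns growth. Hardy \cite{H} proved in 1913 that $S_nf(x)=o(\log n)$ almost everywhere for $f\in L^1$, and he conjectured that this is sharp. According to \cite{G}, no better bound has appeared since. The relation between the two problems is studied in \cite{M}.

We prove the following two theorems, in which $c>0$ is an absolute constant.

\begin{theorem}\label{conv}
If $f\in L^1(\T)$ and
$$\omega(f,t)=O\left(\frac{\exp\big(c(\log\log(1/t))^{1/3}\big)}{\log(1/t)}\right)\quad(t\to0),$$
then $S_nf\to f$ almost everywhere. In particular, (\ref{zyg}) is sufficient.
\end{theorem}

\begin{theorem}\label{growth}
For every $f\in L^1(\T)$ and almost every $x$,
$$S_nf(x)=o\big(e^{-c(\log\log n)^{1/3}}\log n\big).$$
\end{theorem}

Both follow from one dyadic estimate. Let $\cD_k$ be the partition of $[0,1)$ into dyadic intervals of length $2^{-k}$, and let $I_k(x)\in\cD_k$ contain $x$. Write $\langle\cdot\rangle_I$ for the mean over $I$, and let $h_I$ equal $1$ on the left half of $I$ and $-1$ on the right half. Set $G=\mathbb Z/2^N\mathbb Z$ and $e(j)=e^{2\pi ij/2^N}$.

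\begin{theorem}\label{dyad}
There are absolute constants $C,c_1>0$ such that for all measurable $a,b:[0,1)\to G$ and every measurable $\beta$ with $|\beta|\le1$,
$$\sum_{k=0}^{N-1}\int_0^1\big|\big\langle \beta\, h_{I_k(x)}\,e(a(x)b(\cdot))\big\rangle_{I_k(x)}\big|\,dx\le CN\delta_N,$$
where $\delta_N=e^{-c_1(\log N)^{1/3}}$.
\end{theorem}

The trivial bound $N$ corresponds to Hardy's estimate. For (\ref{zyg}) we need more than $\delta_N\to0$: the gain has to be summable along $N=2^j$.

One ingredient of our argument has a counterpart in Lerner's proof of weighted bounds for the Littlewood--Paley square function \cite{L}. There the Chang--Wilson--Wolff inequality \cite{CWW}, in Wilson's weighted form \cite{W}, leads to a discrete square function whose $k$th term sees only the dyadic average $w_k$ of the weight. The weight is then charged once for all scales, through its $A_\infty$ constant. Lemma \ref{cww} is a version of this principle with the entropy $\int w\log w$ in place of the $A_\infty$ constant. Our weights are the conditional densities of $x$ given partial information about the frequency $a(x)$. Revealing $a(x)$ itself costs entropy of order $N$ and gives nothing. Revealing the sum of $a(x)$ and $L$ independent copies of it costs only $N/L$. Most of the proof serves to show that this noisy frequency can replace the true one.

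Several other ideas are borrowed. The monotonicity of entropy increments under convolution is due to Kaimanovich and Vershik \cite{KV}, and conditioning on sums is used in the spirit of \cite{GGMT}. Lemma \ref{flat} is an analytic substitute for approximate duality, for which see \cite{BLR}. The polar decomposition in Section 4 follows a device from quantum communication complexity \cite{JRS}. The averaging over dyadic grids is a variant of Petermichl's \cite{P}.

Section 2 collects the entropy inequalities and proves Lemma \ref{flat}. Section 3 contains the two main constructions. The theorems are proved in Section 4, and Section 5 discusses what remains open.

\section{Preliminaries}
Logarithms are natural, $H$ is Shannon entropy, $\II$ is mutual information, and $C$ denotes absolute constants. A \emph{measure} is a probability measure on $G$, so its entropy is at most $N$. We write $\tilde\nu$ for the reflection of $\nu$, and $\nu^\circ=\nu*\tilde\nu$. The binary entropy $H_2$ satisfies $H_2(p)/p\le1+\log(1/p)$.

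\subsection{Entropy of convolutions}
Set $\partial(\nu,Y)=H(\nu*Y)-H(Y)$. This equals $\II(b;b+v)$ for independent $b\sim\nu$ and $v\sim Y$. By the data processing inequality, it does not increase when $Y$ is convolved with another measure. Also $\partial(\nu*\nu',Y)=\partial(\nu,Y)+\partial(\nu',\nu*Y)$. Hence
\begin{equation}\label{sub}
\begin{gathered}
\partial(\nu,Y)\le\partial(\nu*\nu',Y)\le\partial(\nu,Y)+\partial(\nu',Y),\\
\partial(\nu,\nu^{*L})\le N/L.
\end{gathered}
\end{equation}
For a sequence of measures $\alpha=(\alpha_t)_{0\le t<m}$ put $\alpha_{<t}=\alpha_0*\dots*\alpha_{t-1}$. An empty convolution is the point mass at $0$. For two sequences define
$$\Phi(\alpha,\zeta)=\sum_{t<m}\partial(\alpha_t,\alpha_{<t}*\zeta_{<t}).$$

\begin{lemma}\label{flow}
We have $\Phi(\alpha,\zeta)\le N$ and
$$\Phi(\alpha',\zeta)\le\Phi(\alpha,\zeta)+\sum_t\partial(\alpha'_t,\alpha_{<t}).$$
\end{lemma}

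\begin{proof}
Telescoping gives
$$\Phi(\alpha,\zeta)=H(\alpha_{<m}*\zeta_{<m})-\sum_t\partial(\zeta_t,\alpha_{<t+1}*\zeta_{<t}).$$
This proves the first claim. It also shows that $\Phi(\alpha',\zeta)\le\Phi(\alpha*\alpha',\zeta)$, where the convolution is termwise. Apply (\ref{sub}) to each term of $\Phi(\alpha*\alpha',\zeta)$ and remove factors from the second argument of $\partial$.
\end{proof}

\subsection{An estimate of Chang--Wilson--Wolff type}
Let $x$ be a random point of $[0,1)$, and let $Q_0\supset Q_1\supset\dots\supset Q_n$ be the dyadic intervals of some prescribed generations containing $x$. Let $\cF_t$ be $\sigma$-algebras such that $Q_t$ is $\cF_t$-measurable, and set
$$\theta_t=\log(|Q_t|/|Q_{t+1}|)-H(Q_{t+1}\mid\cF_t).$$
If $x$ is uniform, then $\theta_t=\II(Q_{t+1};\cF_t\mid Q_t)$. Below, $J$ runs over the dyadic subintervals of $Q_t$ of length $|Q_{t+1}|$.

\begin{lemma}\label{cww}
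For $t<n$, let $\Psi_t$ and $\Psi_t(J)$ be $\cF_t$-measurable with values in $[0,1]$. Assume that $c_t=\Psi_t-\sum_J\frac{|J|}{|Q_t|}\Psi_t(J)\ge0$. Then
$$\sum_{t<n}\E c_t\le2\Big(1+\sum_{t<n}\theta_t+\sum_{t<n-1}\PP\big(\Psi_{t+1}>\Psi_t(Q_{t+1})\big)\Big).$$
\end{lemma}

\begin{proof}
Write $\PP(Q_{t+1}=J\mid\cF_t)=w(J)|J|/|Q_t|$. By Jensen's inequality,
$$\sum_J\frac{|J|}{|Q_t|}w(J)\log\frac{1+\Psi_t(J)}{w(J)}\le\log(1+\Psi_t-c_t)\le\log(1+\Psi_t)-\frac{c_t}2.$$
Thus $\frac12\E c_t\le\theta_t+\E\log(1+\Psi_t)-\E\log(1+\Psi_t(Q_{t+1}))$. Sum over $t$, using that all these logarithms lie in $[0,1]$.
\end{proof}

For example, let $x$ have density $w$, let $z$ take values in the unit ball of a Hilbert space, and let $\Psi_k=1-\|\langle z\rangle_{I_k(x)}\|^2$. The lemma gives the square function estimate with averaged weights
\begin{equation}\label{sq}
\sum_k\sum_{I\in\cD_k}\|\langle zh_I\rangle_I\|^2\langle w\rangle_I|I|\le2+2\int w\log w.
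\end{equation}

\subsection{The entropy of a character matrix}
The von Neumann entropy of a positive semidefinite matrix $\rho$ of trace one is $\mathsf S(\rho)=-\operatorname{tr}\rho\log\rho$. It is concave and subadditive. It is also strongly subadditive \cite{LR}: the partial traces of a matrix on a threefold tensor product satisfy
$$\mathsf S(\rho_{123})+\mathsf S(\rho_3)\le\mathsf S(\rho_{13})+\mathsf S(\rho_{23}).$$
See \cite[Ch.~11]{NC} for these facts.

Given measures $\mu,\nu$, let $\psi_b=(\sqrt{\mu(a)}\,e(ab))_{a\in G}$ and define
$$\En(\mu,\nu)=\mathsf S\Big(\sum_b\nu(b)\psi_b\psi_b^*\Big).$$
For a random variable $b$ we write $\En(\mu,b)$ for the value at the law of $b$. We write $\En(\mu,b\mid U)$ for the average of the values at its conditional laws given $U$.

\begin{lemma}\label{vn}
The following statements hold.
\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
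\item $\En$ is symmetric. In each argument it is concave, subadditive under convolution, and invariant under translations and reflection.
\item For finitely valued random variables $U,V$,
$$\En(\mu,b)-\En(\mu,b\mid U)\le\II(U;V)+\En(\mu,b\mid V)-\En(\mu,b\mid U,V).$$
\item For a probability vector $(p_i)$,
$$\En\Big(\mu,\sum p_i\nu_i\Big)\le\sum p_i\En(\mu,\nu_i)+H((p_i)).$$
Moreover, $\En(\mu,\nu)\le\En(\mu,\nu')+\partial(\nu,\nu')$.
\item Suppose that the functions $a\mapsto e(ab)$, $b\in\operatorname{supp}\nu$, are within distance $\delta$ of one subspace of $L^2(\mu)$ of dimension at most $d$, where $d\ge1$. Then $\En(\mu,\nu)\le1+\log d+\delta^2N$.
\end{enumerate}
\end{lemma}

\begin{proof}
$\En$ is the entropy of the squared singular values of the matrix $(\sqrt{\mu(a)}\,e(ab)\sqrt{\nu(b)})$. This gives symmetry and invariance, and concavity is inherited from $\mathsf S$. The vectors $\psi_b$ for $\mu*\mu'$ have the same Gram matrix as the tensor products of those for $\mu$ and for $\mu'$. So subadditivity is inherited as well.

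For (ii), apply strong subadditivity to $\E(\Pi_U\otimes\Pi_V\otimes\psi_b\psi_b^*)$, where the $\Pi$'s are coordinate projections. Its entropy is $H(U,V)+\En(\mu,b\mid U,V)$, and similar formulas hold for its partial traces.

Taking $V=b$ in (ii) gives $\En(\mu,b)\le\En(\mu,b\mid U)+\II(U;b)$. This contains the first part of (iii). If $b$ is the sum of independent variables with laws $\nu,\nu'$, and $U$ is the first summand, it gives $\En(\mu,\nu*\nu')\le\En(\mu,\nu')+\partial(\nu,\nu')$. By (i), $\En(\mu,\nu)\le\En(\mu,\nu*\nu')$.

In (iv), the eigenvalues after the $\lfloor d\rfloor$ largest have sum at most $\delta^2$, and there are at most $2^N$ of them.
\end{proof}

\subsection{Large Fourier coefficients}
The next lemma says that a character matrix with a bias has a substantial part of small entropy.

\begin{lemma}\label{flat}
Let $N\ge4$ and $0<\e<1$. Let $b\in G$ and $\beta$ be random variables with $|\beta|\le1$. Assume that $|\E\beta e(ab)|\ge\e$ for all $a\in\operatorname{supp}\mu$. Then there are a measure $\mu'\le e^{2\sqrt N}\mu$ and a set $V\subset G$ with $\PP(b\in V)\ge\e^2/4$ such that
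$$\En(\mu',\nu)\le C\e^{-4}\sqrt N$$
for every measure $\nu$ supported in $V$.
\end{lemma}

\begin{proof}
Let $p\in(1,2]$ have conjugate exponent $p'=\sqrt N$. Write $\widehat\varphi(a)=\sum_u\varphi(u)e(au)$. Let $\gamma\ge1$ be the norm of the map $\varphi\mapsto\widehat\varphi$ from $\ell^p(G)$ to $L^2(\mu)$, and fix an extremizer $\varphi$ with $\|\varphi\|_p=1$. Since $\|\varphi\|_1\le e^{\sqrt N}$, the measure $\mu'=\gamma^{-2}|\widehat\varphi|^2\mu$ satisfies $\mu'\le e^{2\sqrt N}\mu$.

Set $Z(u)=\E|\varphi(u-b)|$. The transform of $\E\beta\varphi(\cdot-b)$ has $L^2(\mu)$ norm at least $\e\gamma$, so $\e\le\|Z\|_p\le1$. Put $A=(2/\e^2)^{p'-1}$ and, for $j\in G$,
$$U_j=\{u:|\varphi(u)|\le AZ(u+j)\},\qquad s_j=\sum_{u\in U_j}|\varphi(u)|^p.$$
Using H\"older's inequality on $U_b$ and $A^{1-p}=\e^2/2$ off $U_b$, we get
$$\e^2\le\|Z\|_p^p=\E\sum_u|\varphi(u)|Z(u+b)^{p-1}\le\E s_b^{1/p}+\e^2/2.$$
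Hence $V=\{j:s_j^{1/p}\ge\e^2/4\}$ satisfies $\PP(b\in V)\ge\e^2/4$.

Fix $j\in V$, and let $s=s_j\ge\e^4/16$ and $q=\widehat{\varphi\one_{U_j}}/\widehat\varphi$. By the definition of $\gamma$, in $L^2(\mu')$ we have $\|q\|\le s^{1/p}$ and $\|1-q\|\le(1-s)^{1/p}$. Therefore
\begin{align*}
\|q-s\|^2&=(1-s)\|q\|^2+s\|1-q\|^2-s(1-s)\\
&\le s(1-s)\big(s^{1-2/p'}+(1-s)^{1-2/p'}-1\big)\\
&\le s(2^{2/p'}-1)\le 2s/p'.
\end{align*}
Let $g=s^{-1}(\varphi\one_{U_j})(\cdot-j)$. Then $|g|\le16\e^{-4}AZ$ and
\begin{equation}\label{appr}
\|e(j\,\cdot)-\widehat g/\widehat\varphi\|^2_{L^2(\mu')}\le32\e^{-4}N^{-1/2}.
\end{equation}

The operator $\phi\mapsto\widehat{\phi Z}/\widehat\varphi$ from $L^2(Z)$ to $L^2(\mu')$ does not depend on $j$. Its squared Hilbert--Schmidt norm is at most $\|Z\|_1\le e^{\sqrt N}$. Moreover, $\|g/Z\|_{L^2(Z)}\le A_1$, where $A_1=16\e^{-4}Ae^{\sqrt N/2}$. At most $e^{\sqrt N}NA_1^2$ singular values exceed $N^{-1/2}/A_1$, and $\widehat g/\widehat\varphi$ is within $N^{-1/2}$ of the span of the corresponding singular vectors. The logarithm of this dimension bound is at most $C\sqrt N\log(2/\e)$. Now combine (\ref{appr}) with Lemma \ref{vn}(iv).
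\end{proof}

\section{Two key lemmas}
Fix $a,b,\beta$ as in Theorem \ref{dyad}. We may assume that $N$ is large. With a small absolute constant $c_0>0$, to be chosen in Lemma \ref{noise}, set
$$r=\lfloor c_0(\log N)^{1/3}\rfloor,\quad\e=0.99^{r/3},\quad\ell=\lceil\e^{-2}\rceil,\quad m=\lfloor N/\ell\rfloor.$$
Both $1/\e$ and $\ell$ are $N^{o(1)}$. We group the dyadic generations into blocks of length $\ell$, indexed by a time $t$.

Call the nonempty sets $J\cap b^{-1}(j)$, with $J\in\cD_N$ and $j\in G$, \emph{cells}. After changing $b$ on a null set, every cell has positive measure. All sets $B,B'$ below are nonempty unions of cells, and $\nu_B$ is the law of $b$ on $B$.

Suppose that $B\subset Q\in\cD_{t\ell}$ with $t<m$. Let $\Gamma_t(B)$ be the set of $j\in G$ for which some dyadic $I\subset Q$ with $|I|>2^{-\ell}|Q|$ satisfies
\begin{equation}\label{gam}
\Big|\int_{B\cap I}\beta h_I\,e(jb)\Big|\ge\e\max(|B\cap I|,2^{-\ell}|B|).
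\end{equation}
Partitions of $[0,1)$ are regarded as random variables with respect to Lebesgue measure.

\begin{lemma}\label{part}
There are successively finer partitions $\cB_0,\dots,\cB_m$, with $\cB_t$ refining $\cD_{t\ell}$, such that
\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
\item the numbers $\vartheta_t=\II(\cD_{(t+1)\ell};\cB_t\mid\cD_{t\ell})$ have sum at most $N^{1/4}$;
\item $\En(\mu,\nu)\le N^{4/5}$ whenever $t<m$, $B\in\cB_t$, $\operatorname{supp}\mu\subset\Gamma_t(B)$ and $\operatorname{supp}\nu\subset b(B)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Define
$$d(B)=\max\{H(\nu_1*\dots*\nu_n)-nN^{3/4}:n\ge0,\ \operatorname{supp}\nu_i\subset b(B)\}.$$
This is an increasing set function with values in $[0,N]$, and the maximum is attained with $n\le N^{1/4}$. Call $B$ \emph{stable} if every $B'\subset B$ satisfies
$$p\,(d(B)-d(B'))\le N^{3/4}H_2(p),\quad\text{where } p=|B'|/|B|.$$

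To obtain $\cB_t$, start from $\cB_{t-1}\vee\cD_{t\ell}$, or from $\cD_0$ if $t=0$. Split unstable atoms into a violating $B'$ and its complement until all atoms are stable. A split which raises the entropy of the partition by $h$ lowers $\sum_B|B|d(B)$ by at least $N^{3/4}h$, and no refinement raises this sum. So all the splits together add entropy at most $N^{1/4}$. Since
$$H(\cB_{t+1}\mid\cD_{(t+1)\ell})=H(\cB_t\mid\cD_{t\ell})-\vartheta_t+H(\cB_{t+1}\mid\cB_t\vee\cD_{(t+1)\ell}),$$
we obtain (i).

Now fix $B\in\cB_t$, a measure $\nu$ on $b(B)$, and an interval $I$ for which the set $\Gamma$ of solutions of (\ref{gam}) is nonempty. Then $|B\cap I|\ge\e2^{-\ell}|B|$. Let $\mu$ maximize $\En(\cdot,\nu)$ among measures on $\Gamma$. Apply Lemma \ref{flat} on the probability space $B\cap I$, with $\beta h_I$ in place of $\beta$, to get $\mu'$ and $V$. The set $B'=B\cap I\cap b^{-1}(V)$ has relative measure $p\ge\e^32^{-\ell-2}$ in $B$.

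Let $\nu'$ be a convolution attaining $d(B')$. By stability,
$$\partial(\nu,\nu')\le d(B)-d(B')+N^{3/4}\le N^{3/4}(2+\log(1/p)).$$
By subadditivity, $\En(\mu',\nu')\le C\e^{-4}N^{3/4}$. Lemma \ref{vn}(iii) now gives $\En(\mu',\nu)\le C\e^{-4}N^{3/4}$.

With $\eta=e^{-2\sqrt N}$ we can write $\mu=\eta\mu'+(1-\eta)\mu''$, where $\mu''$ is a measure on $\Gamma$. By Lemma \ref{vn}(iii) and maximality,
$$\En(\mu,\nu)\le\eta\En(\mu',\nu)+(1-\eta)\En(\mu,\nu)+H_2(\eta).$$
Hence $\En(\mu,\nu)\le C\e^{-4}N^{3/4}$. Finally, any measure on $\Gamma_t(B)$ is a mixture of fewer than $2^\ell$ measures on such sets $\Gamma$. This adds at most $\ell$ to the bound and proves (ii).
\end{proof}

From now on $x$ is uniform in $[0,1)$ and $Q_t=I_{t\ell}(x)$. For a function $\phi$ on $\cB_t$ put
$$\Av_t\phi(B)=\sum_{B\in\cB_t,\,B\subset Q_t}\frac{|B|}{|Q_t|}\phi(B).$$
Given $B\in\cB_t$, the \emph{experiment in $B$} is the following: choose $y\in B$ uniformly, write $b=b(y)$, and let $B'$ be the atom of $\cB_{t+1}$ containing $y$. We write $\E_{B'}$ for the average over $B'$. For a measure $Y$ set
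$$\iota(B,Y)=\II(B';b+v),$$
where $v\sim Y$ is independent of $y$.

The second lemma constructs a noise $Y_t$ which interacts little with $a(x)$, and which hides $B'$ for most atoms $B$ with $a(x)\in\Gamma_t(B)$.

\begin{lemma}\label{noise}
On an extension of the probability space there are a filtration $(\cT_t)$ and random measures $Y_t$, with $Q_t$ and $Y_t$ both $\cT_t$-measurable, such that
\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
\item $\sum_t\theta_t\le N^{0.01}$, where $\theta_t=\II(Q_{t+1};\cT_t\mid Q_t)$, and also $\sum_t\PP(Y_{t+1}\ne Y_t)\le N^{0.01}$;
\item $\En(\mu_t,Y_t)\le N^{0.81}$, where $\mu_t$ is the law of $a(x)$ given $\cT_t$;
\item $\sum_{t<m}\E\Av_t\one\{a(x)\in\Gamma_t(B),\ \iota(B,Y_t)>\e^2\}\le C\e m$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1. Random tests.}
Let $\xi_0,\dots,\xi_{m-1}$ be independent random seeds, independent of $x$. Each random choice made at time $t$ uses its own independent coordinate of $\xi_t$. Choose $\tau_t$ uniformly in $[0,m]$. Choose an atom $B_t\subset Q_t$ of $\cB_t$ with probability proportional to its measure, and set
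$$\chi_t=\one\{a(x)\in\Gamma_t(B_t)\}.$$
We shall repeatedly use that, for $s\le m$ and $\phi$ independent of $\tau_t$,
\begin{equation}\label{samp}
\E\,\one\{\tau_t\le s\}\phi=\frac sm\E\phi.
\end{equation}

Let $T=200^r$. For $1\le j\le2r+1$, let $\cT_t^j$ be generated by $Q_t$ and by the variables $\xi_u$ and $\chi_u\one\{\tau_u\le T^{2j}\}$ with $u<t$. Given all the seeds, the latter variables form a string of bits of known length, and the expected length is at most $T^{2j}$. By the chain rule,
\begin{equation}\label{bits}
\sum_t\II(Q_{t+1};\cT_t^j\mid Q_t)\le T^{2j}.
\end{equation}

Let $\cG_t^j=\cT_t^j\vee\sigma(\xi_t)$ and $p_t^j=\E(\chi_t\mid\cG_t^j)$. Call $j\in\{1,\dots,2r\}$ \emph{good at time $t$} if
$$\PP(p_t^{j+1}<2^{-r}\mid\cG_t^j)\le0.01.$$
The numbers $p_t^j$ and the property of being good depend on $\xi_t$ only through $B_t$.

For each $j$ we have $\PP(\chi_t=1,\ p_t^{j+1}<2^{-r})\le2^{-r}$. Also, by successive conditioning, the product
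$$\prod_{j=1}^{2r}\one\{p_t^{j+1}\ge2^{-r}\}\cdot0.99^{-\one\{j\text{ is not good}\}}$$
has expectation at most $1$. Consequently,
\begin{equation}\label{good}
\begin{split}
&\PP(\chi_t=1\text{ and fewer than $r$ indices are good at time }t)\\
&\qquad\le2r2^{-r}+0.99^r\le C\e^3.
\end{split}
\end{equation}

\emph{Step 2. A chain of noises.}
Fix indices $1\le j_1<\dots<j_r\le2r$. Put
$$s_i=T^{2j_i+1}\ \ (i\le r),\qquad s_{r+1}=T^{4r+2},\qquad L_i=(2Ts_{r+1})^{r+1-i}.$$
All these numbers are at most $e^{Cr^3}$, which is less than $m$ if $c_0$ is small.

We define random measures recursively in $t$ and, for each $t$, in $i$. A measure defined under a condition is the point mass at $0$ when the condition fails. Let $g_t^0=\nu_{B_t}$. For $1\le i\le r$ set
\begin{align*}
\lambda_t^i&=(g_t^{i-1})^\circ&&\text{if $\tau_t\le s_i$ and $j_i$ is good at time $t$},\\
\zeta_t^i&=((g_t^{i-1})^\circ)^{*L_i}&&\text{if $\tau_t\le Ts_i$ and $\chi_t=1$},
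\end{align*}
and let $\alpha_t^i=(\lambda_t^i)^{*L_i}$ and $Y_t^i=\lambda^i_{<t}$. Next, draw independent $b\sim g_t^{i-1}$ and $v\sim Y_t^i$, and let $g_t^i$ be the conditional law of $b$ given the observed value of $b+v$. Every $g_t^i$ is supported in $b(B_t)$.

Let $Z^i=\zeta^1*\dots*\zeta^i$ termwise, and finish with
$$\alpha_t^{r+1}=(g_t^r)^\circ\ \text{ if $\tau_t\le s_{r+1}$ and $\chi_t=1$},\qquad Y_t^{r+1}=\alpha^{r+1}_{<t}*Z^r_{<t}.$$

By induction, for $i\le r$ the measure $Y_t^i$ is $\cT_t^{j_i}$-measurable, $g_t^i$ and $\alpha_t^i$ are $\cG_t^{j_i}$-measurable, and $Z^i_{<t}$ and $\zeta^i_{<t}$ are $\cT_t^{j_i+1}$-measurable. Also, $Y_t^{r+1}$ is $\cT_t^{2r+1}$-measurable. No $g_t^i$ depends on $\tau_t$.

\emph{Step 3. Geometric decay.}
Let $F_i=\E\Phi(\alpha^i,Z^{i-1})$. We claim that
\begin{equation}\label{decay}
F_{r+1}\le4\cdot100^{-r}N.
\end{equation}
Fix $i\le r$ and write $p_t=p_t^{j_i+1}$. Separating the cases $p_t<2^{-r}$ and $p_t\ge2^{-r}$, we have
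\begin{align*}
\partial(\alpha_t^i,\alpha^i_{<t}*Z^i_{<t})
&\le\one\{p_t<2^{-r}\}\,\partial(\alpha_t^i,\alpha^i_{<t}*Z^{i-1}_{<t})\\
&\quad+2^rp_t\,\one\{\tau_t\le s_i\}\,\partial\big(((g_t^{i-1})^\circ)^{*L_i},\zeta^i_{<t}\big).
\end{align*}
In the first term, the factor $\partial$ is $\cG_t^{j_i}$-measurable and vanishes unless $j_i$ is good. So these terms have total expectation at most $F_i/100$.

In the second term everything is $\cG_t^{j_i+1}$-measurable, so $p_t$ may be replaced by $\chi_t$ under the expectation. By (\ref{samp}), the total expectation is
$$2^rT^{-1}\E\sum_t\partial(\zeta_t^i,\zeta^i_{<t})\le2^rN/T.$$
Thus
\begin{equation}\label{gain}
\E\Phi(\alpha^i,Z^i)\le F_i/100+100^{-r}N.
\end{equation}

Next we compare $\alpha^{i+1}$ with $\alpha^i$. Condition on $g_t^{i-1}$ and $Y=Y_t^i$. The measure $Y$ is symmetric, and $\alpha^i_{<t}=Y^{*L_i}$. Let $b,v$ be the variables defining $g_t^i$, and let $v'\sim Y^{*L_i}$ be independent of them. Then
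\begin{align*}
\E\,\partial(g_t^i,Y^{*L_i})&=H(b+v'\mid b+v)-H(v')\\
&\le H(v'-v)-H(v')\le N/L_i,
\end{align*}
by (\ref{sub}). By symmetry, the same holds for the reflection of $g_t^i$. Hence (\ref{sub}) and (\ref{samp}) give
$$\E\sum_t\partial(\alpha_t^{i+1},\alpha^i_{<t})\le2s_{r+1}L_{i+1}N/L_i=N/T.$$
By Lemma \ref{flow} and (\ref{gain}), $F_{i+1}\le F_i/100+2\cdot100^{-r}N$. Since $F_1\le N$, this proves (\ref{decay}).

\emph{Step 4. The information about $B'$.}
Regard $Y_t^1,\dots,Y_t^{r+1}$ as fixed. In the experiment in a set $B$, let $M_i=b+v_i$ with independent $v_i\sim Y_t^i$. For $B\in\cB_t$ define
$$R_t^i(B)=\II(b;M_i\mid M_1,\dots,M_{i-1}),$$
and define $R_t^i(B')$ by the same formula with $y$ uniform in $B'$. By the chain rule,
$$\Delta_t^i(B):=R_t^i(B)-\E_{B'}R_t^i(B')=\II(B';M_i\mid M_1,\dots,M_{i-1})\ge0.$$
Therefore
\begin{equation}\label{chain}
\iota(B,Y_t^{r+1})\le\sum_{i=1}^{r+1}\Delta_t^i(B).
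\end{equation}

Let $A_t^i$ be the event that $j_i$ is good at time $t$ if $i\le r$, and the event $\chi_t=1$ if $i=r+1$. The measure $g_t^{i-1}$ is distributed as the conditional law of $b$ given $M_1,\dots,M_{i-1}$ in the experiment in $B_t$. So $R_t^i(B_t)$ is the mean of $\partial(g_t^{i-1},Y_t^i)$ over the draws defining $g_t^{i-1}$. By (\ref{sub}), (\ref{samp}) and (\ref{decay}),
\begin{equation}\label{res}
\sum_t\E\,\one_{A_t^i}R_t^i(B_t)\le mN_i/s_i,
\end{equation}
where $N_i=N$ for $i\le r$ and $N_{r+1}=4\cdot100^{-r}N$.

For $\varrho>0$ we apply Lemma \ref{cww} to
$$\Psi_t=\Av_t\min(1,R_t^i(B)/\varrho).$$
Here $\Psi_t(J)$ is the corresponding average of $\min(1,R_t^i(B')/\varrho)$ over the atoms $B'\subset J$. We take $\cF_t=\cT_t^{j_i}$ and $n_i=s_i/T$ if $i\le r$, and $\cF_t=\cT_t^{2r+1}$ and $n_i=s_{r+1}$ if $i=r+1$. By concavity,
$$c_t\ge\varrho^{-1}\Av_t\one\{R_t^i(B)\le\varrho\}\Delta_t^i(B).$$

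Convolving $Y_t^i$ with a further measure cannot increase $R_t^i$. Hence $\Psi_{t+1}>\Psi_t(Q_{t+1})$ is possible only if one of $Y^1,\dots,Y^{i-1}$ changes at time $t$, which requires $\tau_t\le n_i$. Together with (\ref{bits}), this gives $\sum_t\E c_t\le6n_i$.

Combining this with (\ref{res}) and optimizing in $\varrho$, we get
$$\sum_t\E\,\one_{A_t^i}\min(1,\Delta_t^i(B_t))\le\inf_{\varrho>0}\Big(\frac{mN_i}{\varrho s_i}+6\varrho n_i\Big)\le C10^{-r}\sqrt{mN}.$$
Since $\sqrt{mN}\le Cm/\e$, it follows from (\ref{chain}) that
\begin{equation}\label{onep}
\begin{split}
&\sum_t\E\,\chi_t\one\{j_1,\dots,j_r\text{ are good}\}\min(1,\iota(B_t,Y_t^{r+1}))\\
&\qquad\le Cr10^{-r}m/\e.
\end{split}
\end{equation}

\emph{Step 5. Conclusion.}
Let $\cT_t=\cT_t^{2r+1}$. Let $Y_t$ be the convolution of the measures $Y_t^{r+1}$ over all choices of $j_1<\dots<j_r$, of which there are at most $4^r$. Convolution does not increase $\iota$. So (\ref{good}) and (\ref{onep}) give
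$$\sum_t\E\,\chi_t\min(1,\iota(B_t,Y_t))\le C\e^3m+Cr\,0.4^rm/\e\le C\e^3m.$$
This implies (iii).

Each factor of $Y_t$ is, up to reflection, a measure on $b(B_u)$ for some $u<t$ with $\tau_u\le s_{r+1}$ and $\chi_u=1$. The expected number of factors is at most $e^{Cr^3}$. We fix $c_0$ so small that this number and $s_{r+1}$ are at most $N^{0.005}$.

When there are more than $N^{0.01}$ factors, we redefine $Y_t$ to be the point mass at $0$. This happens with probability at most $N^{-0.005}\le\e$, so (iii) still holds. Statement (i) follows from (\ref{bits}), because $Y_t$ changes only when $\tau_t\le s_{r+1}$.

Finally, for each $u$ as above, both $B_u$ and the fact that $\chi_u=1$ are determined by $\cT_t$. Thus $\mu_t$ is supported in $\Gamma_u(B_u)$. Lemma \ref{part}(ii) and subadditivity give (ii).
\end{proof}

\section{Proof of the theorems}

\begin{proof}[Proof of Theorem \ref{dyad}]
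We show that the sum is at most $C\e N$. The terms with $k\ge m\ell$ contribute at most $\ell$.

Divide $\{0,\dots,m-1\}$ into at most $2N^{0.02}$ consecutive \emph{periods}, each of length at most $2mN^{-0.02}$. Let $t^*$ be the first time of the period containing $t$. Within a period we use the fixed measures
$$Y=Y_{t^*},\qquad X=(\mu_{t^*})^{*L},\qquad\text{where } L=\lceil N^{0.04}\rceil.$$
By Lemma \ref{noise}(ii), $\En(X,Y)\le\kappa:=2N^{0.85}$.

Let $F_t$ be the union of the atoms $B\subset Q_t$ of $\cB_t$ with $\iota(B,Y)\le\e^2$. For $t\ell\le k<(t+1)\ell$ and $I=I_k(x)$, split
$$\langle\beta h_Ie(a(x)b)\rangle_I=D_k'+D_k'',$$
where $D_k'$ is the contribution of $F_t$ and $D_k''$ is that of its complement.

\emph{The terms $D''_k$.} By the definition of $\Gamma_t(B)$,
\begin{align*}
|D_k''|\le2\e&+\Av_t\one\{a(x)\in\Gamma_t(B),\ B\not\subset F_t\}\\
&+\sum_{B\subset Q_t}\Big|\frac{|B\cap I|}{|I|}-\frac{|B|}{|Q_t|}\Big|.
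\end{align*}
By Pinsker's inequality, the last sum has expectation at most $\sqrt{2\vartheta_t}$. By Lemma \ref{noise}(i), $\sum_t\PP(Y_t\ne Y_{t^*})\le2mN^{-0.01}$. Lemmas \ref{part}(i) and \ref{noise}(iii) therefore give
\begin{equation}\label{dtwo}
\sum_k\E|D_k''|\le C\e N.
\end{equation}

\emph{A matrix square function.} Let $\psi_j=(\sqrt{X(u)}\,e(-uj))_{u\in G}$. For an atom $B\subset F_t$ and a dyadic interval $J\subset Q_t$ put
$$\rho_{B,J}=\frac1{|J|}\int_{B\cap J}\psi_{b(y)}\psi_{b(y)}^*\,dy.$$
Define a function $d_t\ge0$ on $Q_t$ by
$$d_t(y)^2=\sum_{B\subset F_t}\big\|\rho_{B,J}^{1/2}-\rho_{B,Q_t}^{1/2}\big\|_{HS}^2\qquad(y\in J\in\cD_{(t+1)\ell}).$$
It is $\cT_t$-measurable, and $d_t\le2$. We claim that
\begin{equation}\label{msq}
\sum_t\E\langle d_t^2\rangle_{Q_t}\le C\e^2m.
\end{equation}

Expand $\rho_{B,J}$ and $\rho_{B,Q_t}$ in their eigenbases and use the scalar inequality $(\sqrt p-\sqrt q)^2\le p\log(p/q)-p+q$. Since $\rho_{B,Q_t}$ is the mean of the $\rho_{B,J}$ over $J\in\cD_{(t+1)\ell}$, we obtain
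\begin{align*}
&\operatorname{mean}_J\big\|\rho_{B,J}^{1/2}-\rho_{B,Q_t}^{1/2}\big\|_{HS}^2\\
&\qquad\le\operatorname{mean}_J\operatorname{tr}(\rho_{B,J}\log\rho_{B,J})-\operatorname{tr}(\rho_{B,Q_t}\log\rho_{B,Q_t})\\
&\qquad=\frac{|B|}{|Q_t|}\big(\vartheta(B)+\En(X,b)-\En(X,b\mid J)\big).
\end{align*}
The last line refers to the experiment in $B$: there $J\in\cD_{(t+1)\ell}$ is the interval containing $y$, and $\vartheta(B)=\ell\log2-H(J)\ge0$. Note that $\E\Av_t\vartheta(B)=\vartheta_t$.

Let $K(B)=\En(X,b\mid b+v)$, where $v\sim Y$ is independent of $y$, and define $K(B')$ likewise. Given $b+v$, the law of $b$ is a translate of the law of $-v$. So Lemma \ref{vn}(i) gives $0\le K\le\En(X,Y)\le\kappa$, and also $K(B)\ge\E_{B'}K(B')$. Since $B'$ determines $J$, Lemma \ref{vn}(i) and (ii) give
$$\En(X,b)-\En(X,b\mid J)\le\iota(B,Y)+K(B)-\E_{B'}K(B').$$

Apply Lemma \ref{cww} with $\cF_t=\cT_t$ and $\Psi_t=\Av_tK(B)/\kappa$. Jumps occur only at the ends of periods, so
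$$\sum_t\E\Av_t\big(K(B)-\E_{B'}K(B')\big)\le C\kappa N^{0.02}\le CN^{0.87}.$$
As $\iota(B,Y)\le\e^2$ for $B\subset F_t$ and $\sum_t\vartheta_t\le N^{1/4}$, this proves (\ref{msq}).

\emph{The terms $D_k'$.} For each period choose $u\sim X$, independent of $x$ given $\cT_{t^*}$, and put $s=a(x)+u$. By (\ref{sub}),
\begin{equation}\label{leak}
\II(x;s\mid\cT_{t^*})\le N/L.
\end{equation}

For $J\in\cD_{(t+1)\ell}$, $J\subset Q_t$, consider the operator
$$V\phi=\frac1{|J|}\int_{B\cap J}\phi\,\psi_b\,dy$$
from $L^2(B\cap J,dy/|J|)$ to $\ell^2(G)$. Since $VV^*=\rho_{B,J}$, the polar decomposition gives $V=\rho_{B,J}^{1/2}U$ with $\|U\|\le1$. Let $z_{B,J}=U(\beta e(sb))$.

For a dyadic interval $P\subset Q_t$, let $v_{B,P}$ be the $u$th column of $\rho_{B,P}^{1/2}$ divided by $\sqrt{X(u)}$. Let $z_J$ and $v_P$ be the direct sums of these vectors over $B\subset F_t$. All of them have norm at most $1$. Reading off the $u$th coordinate of $V(\beta e(sb))$, we find
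$$\frac1{|J|}\int_{F_t\cap J}\beta\,e(a(x)b)=(z_J,v_J).$$

Let $z$ be the function on $Q_t$ equal to $z_J$ on each $J$. For $I=I_k(x)$, the function $h_I$ is constant on each $J\subset I$. Replacing $v_J$ by $v_{Q_t}$, we get
\begin{equation}\label{done}
|D_k'|\le\|\langle zh_I\rangle_I\|+\operatorname{mean}_{J\subset I}\|v_J-v_{Q_t}\|.
\end{equation}

Given $x$ and $\cT_{t^*}$, the mean of $\|v_J-v_{Q_t}\|^2$ over $u$ is the value of $d_t^2$ on $J$. So the second term in (\ref{done}) has expectation at most $\E\langle d_t\rangle_I$. By Pinsker's inequality conditionally on $\cT_t$, this is at most $\E\langle d_t\rangle_{Q_t}+\sqrt{2\theta_t}$. By (\ref{msq}) and Lemma \ref{noise}(i), the sum over $k$ is at most $C\e N$.

For the first term in (\ref{done}), the point is that $z$ is determined by $\cT_{t^*}$, $Q_t$ and $s$. As for (\ref{sq}), apply Lemma \ref{cww} to the intervals $I_k(x)$, $k\le m\ell$, with
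$$\cF_k=\cT_{t^*}\vee\sigma(s,I_k(x)),\qquad\Psi_k=1-\|\langle z\rangle_{I_k(x)}\|^2.$$
There are at most $m$ jumps, one for each block. By the chain rule and (\ref{leak}),
$$\sum_k\II(I_{k+1}(x);\cF_k\mid I_k(x))\le\sum_t\theta_t+2N^{0.02}N/L\le CN^{0.98}.$$
Hence
$$\sum_k\E\|\langle zh_{I_k(x)}\rangle_{I_k(x)}\|^2\le C(m+N^{0.98})\le C\e^2N.$$
By Cauchy--Schwarz, $\sum_k\E|D_k'|\le C\e N$. Together with (\ref{dtwo}) and the bound $\e\le Ce^{-c_1(\log N)^{1/3}}$, this completes the proof.
\end{proof}

We now return to the circle. Set $S_N^*f=\max_{n\le2^{N/2}}|S_nf|$.

\begin{lemma}\label{max}
For all $f\in L^1(\T)$ and $\lambda>0$,
$$|\{S_N^*f>\lambda\}|\le C\big(N\delta_N\|f\|_{L^1}/\lambda\big)^{1/2}.$$
\end{lemma}

\begin{proof}
Let $Mf$ be the uncentered Hardy--Littlewood maximal function of the periodic function $f$, and let $E=\{Mf\le1\}$. It suffices to prove that
\begin{equation}\label{onE}
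\int_{E\cap[0,1)}S_N^*f\le CN\delta_N.
\end{equation}
Indeed, by homogeneity and the weak type of $M$, (\ref{onE}) gives
$$|\{S_N^*f>\lambda\}|\le C\|f\|_{L^1}/\eta+CN\delta_N\eta/\lambda$$
for every $\eta>0$, and we optimize in $\eta$.

Let $\phi(t)=\int_0^1h_{[0,1)}(v-t)\,dv$. This function is odd, equals $\min(t,1-t)$ on $[0,1]$, and vanishes for $|t|>1$. The mean of $\langle Fh_I\rangle_I$ over the intervals $I\ni x$ of length $l$ is $\int F(x-t)\,l^{-1}\phi(t/l)\,dt$. The kernel
$$\mathcal K(t)=4\int_{2^{-N}}^1\phi(t/l)\frac{dl}{l^2}=\frac4t\int_{|t|}^{2^N|t|}\phi(v)\,dv$$
is supported in $[-1,1]$, and there it satisfies
$$|\mathcal K(t)-1/t|\le2|t|+|t|^{-1}\one\{|t|<2^{-N}\}.$$
Comparing with the Dirichlet kernel, we get for $n\le2^N$
$$S_nf(x)=\frac1\pi\int f(x-t)\mathcal K(t)\sin(2\pi nt)\,dt+O(Mf(x)).$$

Write $l=2^{-k}l_0$ with $1/2\le l_0\le1$ and $0\le k<N$. If $I_0\ni x$ is uniformly distributed among the intervals of length $l_0$, then its dyadic subinterval $I_k(x)$ is uniformly distributed among those of length $2^{-k}l_0$ containing $x$. By Fubini's theorem, (\ref{onE}) is thus reduced to
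\begin{equation}\label{red}
\sum_{k<N}\int_{E\cap I_0}\big|\big\langle fh_{I_k(x)}e^{2\pi in(x)(\cdot)}\big\rangle_{I_k(x)}\big|\,dx\le CN\delta_N.
\end{equation}
Here $I_0$ is any interval with $1/2\le|I_0|\le1$ that meets $E$, and $n(x)$ is a measurable integer-valued function with $|n(x)|\le2^{N/2}$.

Replacing $e^{2\pi in(x)y}$ by $e(n(x)\lfloor2^Ny\rfloor)$ changes the left side of (\ref{red}) by $O(N2^{-N/2})$. Partition $I_0$ into the dyadic subintervals of generation $N$ that meet $E$ and the maximal dyadic subintervals of generation at most $N$ that do not. On each interval $J$ of this partition, $\langle|f|\rangle_J\le2$. Hence we can choose $b:I_0\to G$ and $\beta$, with $|\beta|\le1$, so that for all such $J$ and all $j\in G$,
$$2\int_{J\cap\{b=j\}}\beta=\int_{J\cap\{\lfloor2^Ny\rfloor\equiv j\}}f.$$
For $x\in E\cap I_0$ and $k<N$, both halves of $I_k(x)$ are unions of intervals $J$. Thus (\ref{red}) follows from Theorem \ref{dyad}, rescaled to $I_0$, with $a(x)=n(x)\bmod2^N$.
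\end{proof}

\begin{proof}[Proof of Theorems \ref{conv} and \ref{growth}]
Take $c=c_1/3$ and $N_j=2^{j+2}$. Then $\sum_j\delta_{N_j}^\gamma<\infty$ for every $\gamma>0$.

Let $f$ be as in Theorem \ref{conv}. By Jackson's theorem, there are trigonometric polynomials $P_j$ of degree at most $2^{2^j}$ such that
$$\|f-P_j\|_{L^1}\le C\omega(f,2^{-2^j})\le C_fN_j^{-1}\delta_{N_j}^{-1/3}.$$
For $2^{2^j}\le n\le2^{2^{j+1}}$ we have
$$|S_nf-f|\le S^*_{N_j}(f-P_j)+|f-P_j|.$$
The second term tends to zero almost everywhere, because its norms are summable. By Lemma \ref{max}, the first term exceeds $\lambda$ on a set of measure at most $C_f\lambda^{-1/2}\delta_{N_j}^{1/3}$. By the Borel--Cantelli lemma it also tends to zero almost everywhere. This proves Theorem \ref{conv}.

For an arbitrary $f\in L^1$, Lemma \ref{max} with $\lambda=N_j\delta_{N_j}^{1/2}$ and the Borel--Cantelli lemma show that, for almost every $x$,
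$$S^*_{N_j}f(x)\le N_j\delta_{N_j}^{1/2}$$
for all large $j$. Since $\log n\le N_j\le C\log n$ for $2^{2^j}\le n\le2^{2^{j+1}}$, Theorem \ref{growth} follows.
\end{proof}

\section{Concluding remarks}
\subsection{On the optimal modulus}
Theorem \ref{conv} covers $\omega(f,t)=O\big((\log\log\frac1t)^A/\log\frac1t\big)$ for every $A$. It does not reach $(\log\frac1t)^{-\gamma}$ for any $\gamma<1$, while Antonov's example rules out $\gamma<1/2$. We expect the following.

\begin{con}\label{pow}
There is $\gamma<1$ such that $\omega(f,t)=O\big((\log\frac1t)^{-\gamma}\big)$ implies that $S_nf\to f$ almost everywhere.
\end{con}

By the argument above, Conjecture \ref{pow} would follow from Theorem~\ref{dyad} with $\delta_N$ replaced by any negative power of $N$.

\subsection{Where the loss occurs}
Lemmas \ref{flat} and \ref{part} already save powers of $N$, and the restriction on $\delta_N$ comes from Lemma \ref{noise} alone. Its proof has $r$ rounds, each gaining a constant factor. Consecutive test rates differ by a factor $e^{Cr}$, so the largest rate is $e^{Cr^2}$. The multiplicities $L_i$ then reach $e^{Cr^3}$, and they have to stay below a small power of $N$. This is the source of the exponent $1/3$, which we have no reason to think is optimal.

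\end{document}
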